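\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\cc}{\subset\subset}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hol}{\operatorname{Hol}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

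\title[Plateau nodes and a Bernstein theorem]{Plateau nodes and a Bernstein theorem\\ in a soap film capillarity model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In capillarity theory a soap film consists of collapsed surfaces joined by liquid regions of negative pressure. We classify the entire minimizers of the corresponding energy in $\R^3$. Apart from the empty film and the plane there are exactly two: the straight Plateau border and one tetrahedral node. The node has flat films and convex air chambers, and is obtained from a Minkowski problem in a cone. As the pressure tends to $-\infty$, it is the shape taken by minimizers at every tetrahedral point.

\medskip
\noindent\textsc{Keywords:} Plateau borders, Plateau's laws, Bernstein theorem, coconvex sets, mean width.

\noindent\textsc{AMS Math Subject Classification (2020):} 49Q05 (primary), 49Q20, 52A40, 53A10.
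\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the description of soap films as thin liquid regions that was proposed in \cite{MSS} and developed by King, Maggi and Stuvard in \cite{KMS1,KMS2,KMS3}. A minimizer has a wet part, which holds the liquid, and may have a dry part, made of collapsed surfaces that are counted twice. Collapsing outside the liquid forces the pressure to be non-positive \cite{KMS2}, and in $\R^3$ such collapsed surfaces are smooth \cite{KMS3}. The triple lines and tetrahedral points of Plateau's laws \cite{Tay} must therefore be replaced by liquid. Maggi, Novack and Restrepo proved that the wet and dry parts meet tangentially \cite{MNR1}, and that the liquid shrinks onto the triple lines as its volume vanishes \cite{MNR2}. Wellington \cite{Wel} treats foams.

These results say where the liquid is. We ask for its shape, which is seen by blowing up at the length scale set by the pressure. Along a triple line one expects a {\bf Plateau border}, a channel bounded by three circular cylinders. At a tetrahedral point four borders meet in a {\bf node}. Nodes have been computed numerically \cite{PWB}, and the wet versions of two other cones have been found to be unstable \cite{BM,Bra}. To our knowledge it was not known whether the tetrahedral node minimizes the energy against all competitors, or whether a minimizing node has to be unique or symmetric. We prove, with no assumption on symmetry, topology or growth, that:
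\begin{enumerate}
\item[(i)] an entire minimizer in $\R^3$ is empty, a plane, the straight Plateau border, or one specific node, and each of these is a minimizer (Theorem \ref{thm main});
\item[(ii)] in the dry limit, minimizers converge to this node after rescaling near any tetrahedral point (Theorem \ref{thm dry limit}).
\end{enumerate}
The main case is the node. We erode each air chamber by the unit ball and translate it by a vector of the paired calibration of Lawlor and Morgan \cite{LM}. The resulting sets are still disjoint. The chambers are mean convex, so a recent inequality of Topping \cite{Top} bounds the energy from below by a functional of the convex hulls of these sets. We then minimize this functional by means of a new inequality of Minkowski type for the region left uncovered by four convex sets (Theorem \ref{thm hollow}).

\medskip

Section \ref{sec statements} contains the definitions and the statements, and Section \ref{sec basic} some basic properties of minimizers. Theorem \ref{thm hollow} is proved in Section \ref{sec hollow}. Section \ref{sec infinity} studies entire minimizers at infinity, and Section \ref{sec main} classifies them. In Section \ref{sec last} we prove Theorem \ref{thm dry limit} and the minimality of the node.

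\section{Statements}\label{sec statements}

\subsection{Notation} We work in $\R^3$ unless the plane is mentioned. We write $B_r(x)$ for open balls, $\BB$ for the closed unit ball, $|X|$ for Lebesgue measure and $P(X;O)$ for relative perimeter \cite{Mag}. The mean curvature $H$ is the sum of the principal curvatures, and is positive for balls. The support function of a nonempty set $X$ is $h_X(\om)=\sup_{x\in X}x\cdot\om$, and
\[
M(X):=\int_{\SS^2}h_X\,d\H^2\in[0,\infty]
\]
is $2\pi$ times its mean width. Steiner's formula, for convex bodies, and Urysohn's inequality, for all sets, give
\begin{equation}\label{steiner}
P(X+\BB)-|X+\BB|=M(X)-|X|+\frac{8\pi}3\,,\qquad |X|\le\frac{M(X)^3}{48\pi^2}\,.
\end{equation}

\subsection{The model at prescribed pressure} A {\bf partition} is a finite or countable family $U=(U_i)$ of disjoint sets of locally finite perimeter, the {\bf chambers}, some of which may be empty. Its {\bf liquid} is $L=\R^3\setminus\bigcup_iU_i$. For $\Lambda>0$ let
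\[
\E_\Lambda(U;O):=\sum_iP(U_i;O)+\Lambda\,|L\cap O|\,.
\]
A surface between a chamber and the liquid is counted once. A surface between two chambers, called {\bf dry}, is counted twice. We call $U$ a {\bf minimizer} in an open set $O$ if $\E_\Lambda(U;O')\le\E_\Lambda(V;O')$ and $\E_\Lambda(U;O')<\infty$ whenever $V$ is a partition that agrees with $U$ outside a compact subset of an open set $O'\cc O$. A minimizer in $\R^3$ is {\bf entire}. Since $\E_\Lambda(U;O)=\Lambda^{-2}\E_1(\Lambda U;\Lambda O)$, we take $\Lambda=1$ and write $\E=\E_1$ unless otherwise stated.

This is the local form of the model in \cite{KMS2}, with the pressure prescribed in place of the volume. In a ball away from the wire, the chambers are the components of the complement of the film and the liquid. If nothing collapses inside the liquid, the relaxed energy of \cite{KMS2} is $\sum_iP(U_i)$, and the Lagrange multiplier is $\lambda=-\Lambda$.

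Let $v_1,\dots,v_4\in\SS^2$ be the vertices of a regular tetrahedron, and set
\[
C_i:=\{x:x\cdot v_i\ge x\cdot v_j\ \ \forall j\}\,,\qquad\nu_{ij}:=\frac{v_j-v_i}{|v_j-v_i|}\,,\qquad w_i:=-\sqrt{3/2}\;v_i\,.
\]
Then $w_i-w_j=2\nu_{ij}$ and $w_i\cdot\nu_{ij}=1$, so that $\BB-w_i\subset C_i$. The outer unit normals of $C_i$ fill the spherical triangle $T_i$ with vertices $\nu_{ij}$, $j\ne i$. The partition $(C_i)$ is the $T$-cone. Dropping the index $4$ from the definition gives three wedges $C_i^Y$, which form the $Y$-cone. By a {\bf cone} we mean a rigid copy, with any labels, of the $T$-cone, the $Y$-cone, a pair of complementary half-spaces, or the single chamber $\R^3$. Its {\bf faces} are the interfaces between its chambers, and its {\bf axes} are the lines or half-lines where three faces meet.

We use two known results. A {\bf dry minimizer} is a partition without liquid that minimizes $\sum_iP(U_i)$ among such partitions, under compactly supported changes.

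\begin{theorem}[David {\cite[Theorem 1.9]{Dav}}]\label{thm david}
Every entire dry minimizer is a cone.
\end{theorem}

David's statement concerns closed sets that minimize area among competitors separating the same points outside a ball. The closure of the interfaces of a dry minimizer is such a set, because the components of the complement of a competitor can be labeled to give a partition. See \cite{CL} for general Almgren minimizers.

\begin{theorem}[Schneider \cite{Sch1,Sch2}]\label{thm schneider}
Let $C\subset\R^n$ be a pointed closed convex cone with nonempty interior, and let $T$ be the set of its outer unit normals. Call a closed convex set $A\subset C$ {\rm $C$-close} if $0<|C\setminus A|<\infty$.
\begin{enumerate}
\item[(i)] The quantity $|C\setminus A|^{1/n}$ is convex under Minkowski combinations of $C$-close sets.
\item[(ii)] Every nonzero finite Borel measure on the interior of $T$ is the surface area measure $S_A$ of exactly one $C$-close set $A$.
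\item[(iii)] If $A,D$ are $C$-close, then $\int h_D\,dS_A\ge-n\,|C\setminus A|^{(n-1)/n}|C\setminus D|^{1/n}$, with equality if and only if $D$ is a dilate of $A$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $A_i$ be the $C_i$-close set whose surface area measure is $\H^2$ on the interior of $T_i$. Thus $\pa A_i$ has Gauss curvature one inside $C_i$. The {\bf standard border} $\bY$, the {\bf standard node} $\bN$, and a reference partition $\bS$ have chambers
\[
\bY_i:=C_i^Y-w_i+\BB\,,\qquad\bN_i:=A_i-w_i+\BB\,,\qquad\bS_i:=C_i-w_i+\BB\,.
\]
\end{definition}

The liquid in a cross-section of $\bY$ is the region between three mutually tangent unit circles. Far out along each axis, $\bS$ is a copy of $\bY$. The chambers $\bN_i\subset C_i$ are convex, and by uniqueness $\bN$ has all the symmetries of the tetrahedron. Passing from Gauss curvature one to mean curvature one by a parallel surface is Bonnet's classical construction.

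Let $V_0:=\sum_i|C_i\setminus A_i|$. By symmetry, $\bigcup_i(C_i\setminus A_i)$ has perimeter $\sum_i\H^2(T_i)=12\arccos(1/3)-4\pi<4\pi$. The isoperimetric inequality gives
\begin{equation}\label{V0}
V_0<4\pi/3\,.
\end{equation}

\subsection{Main results}

\begin{theorem}[Bernstein theorem]\label{thm main}
A partition is an entire minimizer of $\E$ if and only if, up to rigid motions, labels and null sets, it is the single chamber $\R^3$, a pair of complementary half-spaces, the standard border $\bY$, or the standard node $\bN$.
\end{theorem}

In particular, every nontrivial compactly supported change of $\bN$ strictly increases the energy, whatever its size or topology.

\begin{theorem}[Tetrahedral points in the dry limit]\label{thm dry limit}
Let $\Lambda_k\to\infty$, and let $U^k$ be minimizers of $\E_{\Lambda_k}$ in $B_1$. Suppose that they converge in $L^1$ to a partition in which four chambers have density $1/4$ at the origin, as they do at a tetrahedral point. Then there are points $x_k\to0$ and rotations $Q_k$ such that, after relabeling, $Q_k\Lambda_k(U^k-x_k)\to\bN$, with local $C^1$ convergence of the boundaries.
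\end{theorem}

\begin{remark}
Theorem \ref{thm dry limit} is stated at prescribed pressure. At prescribed volume one must also check that the blow-ups minimize $\E$ before applying Theorem \ref{thm main}. We do not carry this out here.
\end{remark}

The geometric core of the proof is the next inequality. The {\bf hollow} $\Hol(D)$ of a family of sets $D=(D_i)$ is the complement of their union.

\begin{theorem}[Minkowski inequality for hollows]\label{thm hollow}
Let $D_1,\dots,D_4$ be nonempty closed convex sets with $D_i+C_i=D_i$. Suppose that $h_{D_i}$ is integrable on $T_i$ and that $|\Hol(D)|<\infty$. Then
\begin{equation}\label{hollow ineq}
\sum_i\int_{T_i}h_{D_i}\,d\H^2\ge-3\,V_0^{2/3}\,|\Hol(D)|^{1/3}\,.
\end{equation}
If equality holds and $|\Hol(D)|=V_0$, then $D_i=A_i+a$ for all $i$ and some $a\in\R^3$.
\end{theorem}

The sets $D_i$ are allowed to overlap. This is essential, since the convex hulls of two chambers overlap as soon as the film between them is not flat. The rest of the proof compares the energy of a minimizer with that of $\bS$ in large tetrahedra. Minimality bounds the difference from above by $-2V_0$. Erosion and Theorem \ref{thm hollow} bound it from below by the same number, and the equality case identifies the minimizer.

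\section{Basic properties of minimizers}\label{sec basic}

\begin{lemma}\label{lemma basic}
Let $U$ be a minimizer in $O$.
\begin{enumerate}
\item[(i)] If $F\Delta U_i\cc O'\cc O$, then $P(U_i;O')\le P(F;O')+|U_i\setminus F|$.
\item[(ii)] If $B_r(x)\cc O$, then $\E(U;B_r(x))\le8\pi r^2$. For every $Z\in C^1_c(O;\R^3)$,
\begin{equation}\label{first variation}
\sum_i\int_{\pa U_i}\Div^{\pa U_i}Z\,d\H^2+\int_L\Div Z=0\,.
\end{equation}
\item[(iii)] If $U$ is entire, no chamber has a bounded component.
\end{enumerate}
\end{lemma}

Almost minimality of the chambers goes back to \cite{MNR1}. By (i) and \cite[Part III]{Mag}, the chambers are open sets with $C^{1,\alpha}$ boundaries. At unit distance from $\pa O$ they satisfy uniform $C^{1,\alpha}$ and density estimates at unit scale. Moreover $0\le H\le1$, and $H=1$ where $\pa U_i$ touches no other chamber. For entire minimizers, $H\ge0$ implies that $d_i:=\dist(\cdot,\R^3\setminus U_i)$ is superharmonic in $U_i$.

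\begin{proof}
(i) For $F\subset U_i$, turn $U_i\setminus F$ into liquid. For $F\supset U_i$, let $V$ have least perimeter among the sets containing $U_i$ and agreeing with it outside a given compact set. If $j\ne i$, then $V\setminus U_j$ is one of these sets. Hence the inequality $P(U_j\setminus V)+P(V\setminus U_j)\le P(U_j)+P(V)$ gives $P(U_j\setminus V)\le P(U_j)$. The partition formed by $V$ and the sets $U_j\setminus V$ has no more liquid than $U$, so $P(U_i)\le P(V)$. A general $F$ is handled by using $F\cap U_i$ and $F\cup U_i$.

(ii) Fill the ball with one chamber, and compare with diffeomorphic images.

(iii) Let $V$ be a bounded component. If it shares positive area with another chamber, merging the two lowers the energy. Otherwise $H=1$ a.e.\ on $\pa V$. Then $2P(V)=3|V|$ by the divergence theorem, and turning $V$ into liquid lowers the energy.
\end{proof}

The lemma also holds in the plane, with the obvious changes. Compactness follows from (ii), from \cite[Theorem 4.19]{AFP}, and from the usual gluing along spheres. Minimizers in balls exhausting $\R^3$ subconverge, after relabeling, to an entire minimizer, and the boundaries converge locally in $C^1$. If $U^k$ minimizes in $B_{R_k}$, $\rho_k\to\infty$ and $R_k/\rho_k\to\infty$, then $U^k/\rho_k$ subconverges in $L^1_{\rm loc}$ to an entire dry minimizer, which is a cone by Theorem \ref{thm david}.

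\begin{lemma}\label{lemma dry}
There are $\e_0,R_0>0$ with the following property. If $U$ is a minimizer in $B_R$, $R\ge R_0$, and $|B_R\setminus(U_1\cup U_2)|\le\e_0R^3$, then $U_1\cup U_2$ has full measure in $B_{R/2}$. In particular $U_1$ minimizes perimeter in $B_{R/2}$.
\end{lemma}

\begin{proof}
Let $m(r)=|B_r\setminus(U_1\cup U_2)|$. In $B_r$, keep whichever of $U_1,U_2$ has less perimeter, and give everything else to the other. For a.e.\ $r$ this comparison yields
\[
\sum_{i>2}P(U_i;B_r)+|L\cap B_r|\le2m'(r)\,.
\]
By the isoperimetric inequality, $\min\{m,m^{2/3}\}\le Cm'$. For small $\e_0$ we get $m(3R/4)\le1$, and then $m(2R/3)\le e^{-cR}$. For large $R$ the density estimates exclude the other chambers from $B_{3R/5}$.

Suppose that some $x\in B_{R/2}$ lies in the closure of neither $U_1$ nor $U_2$. In a ball of fixed radius about $x$, the boundaries $\pa U_1$ and $\pa U_2$ are then Lipschitz graphs $f\le g$, and $w=g-f$ is as small as we wish. Since $H\ge0$, $w$ is a subsolution of a uniformly elliptic equation in divergence form. Moving the two graphs toward each other by small multiples of $\eta^2w$, where $\eta$ is a cut-off function, gives $\int\eta^2w\le C\int w^2|\nabla\eta|^2$. By the local maximum principle, $q(r)=r^{-2}\sup_{B_r}w$ satisfies $q(r/4)\le Cq(r)^2$. Hence $q(r)\to0$, contradicting $w>0$ at the center.
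\end{proof}

We say that $U$ is {\bf $h$-close} to a cone $\bC$ in a ball if each point of the ball at distance more than $h$ from the faces of $\bC$ has the same label in $U$ as in $\bC$. For an entire minimizer $U$, let $\beta(x,r)\le r$ be the infimum of the $h$ for which $U$ is $h$-close to some cone in $B_r(x)$. We shall use three facts, in which $c$ is small and $r$ is large.
\begin{enumerate}
\item[(F1)] Let $U$ be $h$-close in $B_r(x)$ to two half-spaces whose interface contains $x$, with $h\le cr$. Then the film in $B_{r/4}(x)$ is a dry minimal graph over the interface, with gradient at most $Ch/r$.
\item[(F2)] $\sup_x\beta(x,r)/r\to0$ as $r\to\infty$.
\item[(F3)] Let $U$ be $h$-close to both $\bC$ and $\bC'$ in $B_r(x)$, with $h\le cr$. Then each face of $\bC$ meeting $B_{r/2}(x)$ has a counterpart in $\bC'$ with the same labels, which meets $B_{3r/4}(x)$. The planes of the two faces are within $Ch$ of each other in $B_r(x)$.
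\end{enumerate}
Fact (F1) follows from Lemma \ref{lemma dry} and De Giorgi's theorem. Fact (F2) follows from compactness: by Lemma \ref{lemma dry} and the density estimates for perimeter minimizers, $L^1$ convergence to a cone is uniform away from its faces. Fact (F3) holds because such a face contains a disk in $B_{3r/4}(x)$ whose radius and distance from the other faces are comparable to $r$, and because the chambers of a cone are convex.

\section{Proof of Theorem \ref{thm hollow}}\label{sec hollow}

We begin in the plane. Let $Q_1=\{x\ge|y|\}$, $Q_2=-Q_1$, $Q_3=\{y\ge|x|\}$ and $Q_4=-Q_3$. The two coordinate reflections generate a group of order four that permutes these quadrants.

\begin{lemma}\label{lemma planar hollow}
Let $D_1,\dots,D_4\subset\R^2$ be closed convex sets with recession cones $Q_1,\dots,Q_4$ and $|\Hol(D)|<\infty$. Let $\bar D$ be the Minkowski average of the four images of $D$ under the group, each labeled according to its recession cones. Then $|\Hol(\bar D)|\le|\Hol(D)|$.
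\end{lemma}

\begin{proof}
We may shrink the sets $D_i$ if this changes neither their union nor their recession cones, because $\bar D$ only gets smaller. Null sets are ignored.

\medskip\noindent{\it Step one: cutting.} Consider two closed convex sets whose recession cones are adjacent sectors, with angles less than $\pi$ and adding up to at least $\pi$. Suppose that no strip parallel to the common ray separates the sets. This is the case in a family whose recession cones tile the plane and whose hollow has finite area. Write the sets as epigraphs of extended-valued convex functions in the direction of the common ray. By the condition on the angles, the difference of the two functions is monotone, and it takes both signs. So there is a line parallel to the ray such that cutting each set to its own side of the line leaves the union unchanged.

\medskip\noindent{\it Step two: three sets.} Consider triples whose recession cones are three fixed sectors, of angles $3\pi/4$, $3\pi/4$ and $\pi/2$, which tile the plane. We claim that the area of the hollow is convex under Minkowski combinations of such triples. After cutting the three adjacent pairs, each set lies in a translate of its sector, and these translates are bounded by three lines. The hollow consists of the triangle enclosed by the lines and of the complement of each set in its translated sector. The area of the triangle is the square of a linear function of the positions of the lines. The other three areas are convex by Theorem \ref{thm schneider}(i). The claim follows.

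\medskip\noindent{\it Step three: separated sets.} Suppose that a vertical line separates $D_1$ from $D_2$ and a horizontal line separates $D_3$ from $D_4$. Cut the four adjacent pairs. In coordinates $(\xi,\eta)$ along the diagonals, the sets now lie in four quadrants
\[
\{\xi\ge a,\ \eta\ge b\}\,,\quad\{\xi\le a,\ \eta\ge b'\}\,,\quad\{\xi\le a',\ \eta\le b'\}\,,\quad\{\xi\ge a',\ \eta\le b\}\,,
\]
whose indicator functions add up to $1+(1_{\xi>a}-1_{\xi>a'})(1_{\eta>b}-1_{\eta>b'})$. The sets are pairwise disjoint. With $p=a'-a$ and $q=b'-b$, we get
\[
|\Hol(D)|=-pq+\sum_i|(\text{quadrant of }D_i)\setminus D_i|\,.
\]
All the separations pass to $\bar D$, so the same formula holds for it. Each reflection exchanges $p$ and $q$. Hence averaging replaces $-pq$ with $-(p+q)^2/4\le-pq$. It does not increase the sum, by Theorem \ref{thm schneider}(i).

\medskip\noindent{\it Step four: the general case.} Suppose that no vertical line separates $D_1$ from $D_2$, so that every vertical line meets $D_1\cup D_2$. Write $X^\downarrow$ and $X^\uparrow$ for the closed sets swept out by moving $X$ down or up. Let
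\[
\Delta^+(D):=\Hol(D_1^\downarrow,D_2^\downarrow,D_3)\,,\qquad\Delta^-(D):=\Hol(D_1^\uparrow,D_2^\uparrow,D_4)\,.
\]
These two sets are disjoint. Assume first that $D_4\subset D_1^\downarrow\cup D_2^\downarrow$ and $D_3\subset D_1^\uparrow\cup D_2^\uparrow$. Then $\Delta^\pm(D)\subset\Hol(D)$, and step two gives
\[
|\Delta^+(\bar D)|+|\Delta^-(\bar D)|\le|\Delta^+(D)|+|\Delta^-(D)|\le|\Hol(D)|\,.
\]
The sets $\bar D_1$ and $\bar D_2$ are mirror images, and $\bar D_1$ is mapped into itself by translations to the right. So their sections by any vertical line are nested. It follows that $\Hol(\bar D)\subset\Delta^+(\bar D)\cup\Delta^-(\bar D)$, and we are done.

Otherwise there is, say, a point $z\in D_4\setminus(D_1^\downarrow\cup D_2^\downarrow)$. If $z'\in D_1$ lies to the left of $z$, then $z'+Q_1$ misses the upward ray from $z$. This means that $z'\in z+Q_4\subset D_4$. The same holds for the points of $D_2$ to the right of $z$. So we can cut $D_1$ and $D_2$ along the vertical line through $z$ without changing the union.

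We have thus either proved the lemma or separated $D_1$ from $D_2$ by a vertical line. The same argument, rotated by $\pi/2$, either proves the lemma or separates $D_3$ from $D_4$ by a horizontal line. Step three then applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm hollow}]
{\it Step one: symmetrization.} The function $h_{D_i}$ is finite in the interior of $T_i$, so the recession cone of $D_i$ is exactly $C_i$. The group $S_4$ acts by the symmetries of the tetrahedron. For a probability vector $c$ on $S_4$, let $D^c_i$ be the closure of $\sum_gc_g\,g^{-1}D_{g(i)}$. The left side of \eqref{hollow ineq} is the same for $D^c$ as for $D$.

Averaging over the subgroup generated by $(12)$ and $(34)$ does not increase the volume of the hollow. Indeed, this subgroup preserves each plane orthogonal to $v_1+v_2$. In such a plane the sections of the $D_i$ have recession cones $Q_1,\dots,Q_4$, and the section of an average contains the average of the sections. So Lemma \ref{lemma planar hollow} and Fubini's theorem apply. The same holds for the two conjugate subgroups.

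The set of $c$ with $|\Hol(D^c)|\le|\Hol(D)|$ is closed by Fatou's lemma, and is mapped into itself by these three averaging operations. An element of least Euclidean norm is fixed by all three. It is therefore invariant under all transpositions, and so is the uniform distribution. Call the corresponding family $\bar D$.

\medskip\noindent{\it Step two: the inequality.} Let $x\in C_i\cap\bar D_j$. Its mirror image $x'$ under $(ij)$ lies in $\bar D_i$, and $x-x'$ is a nonnegative multiple of $v_i-v_j\in C_i$. Hence $x\in\bar D_i$. Thus $\Hol(\bar D)=\bigcup_i(C_i\setminus\bar D_i)$, and Theorem \ref{thm schneider}(iii) gives
\[
\sum_i\int_{T_i}h_{D_i}=4\int_{T_1}h_{\bar D_1}\ge4\int_{T_1}h_{\bar D_1\cap C_1}\ge-3V_0^{2/3}|\Hol(\bar D)|^{1/3}\ge-3V_0^{2/3}|\Hol(D)|^{1/3}\,.
\]

\medskip\noindent{\it Step three: equality.} If equality holds and $|\Hol(D)|=V_0$, then $\bar D_1\cap C_1=A_1$, and $h_{\bar D_1}=h_{A_1}$ a.e.\ on $T_1$. So $\bar D_1=A_1$. Let $a_{ij}=h_{D_i}(\nu_{ij})$. The average of these twelve numbers is $h_{A_1}(\nu_{12})=0$. Also $a_{ij}+a_{ji}\ge0$, since otherwise the hollow contains an infinite piece of a slab. Hence $a_{ij}=-a_{ji}$. Likewise $a_{ij}+a_{jk}+a_{ki}=0$, since otherwise the hollow contains a half-infinite triangular prism. Therefore $a_{ij}=a\cdot\nu_{ij}$ for some $a$, and $D_i\subset C_i+a$.

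We may take $a=0$, because $\sum_i\int_{T_i}\om\,d\H^2=0$. Now $|\Hol(D)|=\sum_i|C_i\setminus D_i|$. Theorem \ref{thm schneider}(iii), applied to each $D_i$, and the strict concavity of $t^{1/3}$ give $D_i=A_i$.
\end{proof}

\section{Entire minimizers at infinity}\label{sec infinity}

In this section $U$ is an entire minimizer. Near an axis we use coordinates $t$ along the axis and $s$ across it in each face. The three faces are oriented cyclically, so that $\sum\nu_{ij}=0$.

\begin{lemma}\label{lemma tube}
Let $0<\g<1$, $\kappa\ge1$, $r_*=C\kappa^{1/(1-\g)}$ and $R\ge Cr_*$, with $C=C(\g)$ large. Suppose that $\beta(x,r)\le\kappa r^\g$ for all $x$ and all $1\le r\le R$. Suppose also that $U$ is $\kappa R^\g$-close in $B_R$ to a $Y$-cone with axis $\R e$. Then each plane $te+e^\perp$, $|t|\le R/2$, contains a point $z=z(t)$ with the following property. In this plane, at distances between $r_*$ and $cR$ from $z$, the film consists of three dry sheets. They are minimal graphs $x\cdot\nu_{ij}=u_{ij}$ over the faces and, with $s$ measured from $z$ and a larger constant $C$,
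\begin{equation}\label{tube}
|z-te|\le C\kappa R^\g\,,\qquad|u_{ij}-z\cdot\nu_{ij}|\le C\kappa s^\g\,,\qquad|\nabla u_{ij}|\le C\kappa s^{\g-1}\,.
\end{equation}
The disks of radius $r_*$ about the points $z(t)$ carry a total energy of at most $Cr_*R$.
\end{lemma}

\begin{proof}
Let $r_m=8^{-m}R/2$ and $z_0=te$. Suppose that $U$ is $C\kappa r_m^\g$-close in $B_{r_m}(z_m)$ to a $Y$-cone with axis through $z_m$. Take a nearly optimal cone in $B_{r_m/2}(z_m)$. By (F3), in $B_{r_m/4}(z_m)$ it is a rigid image of the previous cone, with displacement at most $C\kappa r_m^\g$. Let $z_{m+1}$ be the point where its axis meets $te+e^\perp$. The rotations add up to at most $C\kappa r_m^{\g-1}$, which is small as long as $r_m\ge cr_*$. We stop at that scale, and call the last point $z$.

The displacements at scales below $r$ add up to at most $C\kappa r^\g$. So at each of these scales $r$, $U$ is $C\kappa r^\g$-close in $B_r(z)$ to the translate of the original cone through $z$. Now (F1) gives \eqref{tube}. The disks are covered by $CR/r_*$ balls of radius $Cr_*$, and Lemma \ref{lemma basic}(ii) gives the last claim.
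\end{proof}

The next proof follows Simon's method of estimates by scaling \cite{Sim}.

\begin{proposition}\label{prop flat}
For each $\g\in(0,1)$ there is $\kappa$ such that $\beta(x,r)\le\kappa r^\g$ for all $x$ and all $r\ge1$.
\end{proposition}

\begin{proof}
{\it Step one: blow-up.} Let $N(\eta)$ be the supremum of $\beta(x,r)/(r^\g+\eta r)$ over all $x$ and all $r\ge1$. It is finite for $\eta>0$, and we must show that it stays bounded as $\eta\to0$. If it does not, choose $\eta_k$ with $N(\eta_k)\to\infty$, and $x_k,\rho_k$ attaining half the supremum. Put $h_k=\beta(x_k,\rho_k)$. Then $h_k\rho_k^{-\g}\to\infty$, so $\rho_k\to\infty$, and $\e_k:=h_k/\rho_k\to0$ by (F2). Moreover
\begin{equation}\label{beta bound}
\beta(x,r)\le2h_k\max\{(r/\rho_k)^\g,\,r/\rho_k\}\qquad\text{for all $x$ and all $r\ge1$}\,.
\end{equation}
Along a subsequence, $U^k=(U-x_k)/\rho_k$ converges to a cone $\bC$. Fix a large ball containing a vertex of $\bC$. By \eqref{beta bound} and (F3), after rigid motions tending to the identity, $U^k$ is $C\e_k$-close to $\bC$ in this ball. Applying (F3) in successive dyadic balls, we find that $U^k$ is $C\e_kR\log R$-close to $\bC$ in $B_R$, for each $R\ge2$ and large $k$.

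By (F1), away from the axes the film is a minimal graph $u^k_{ij}$ over the faces. Along a subsequence $u^k_{ij}/\e_k$ converges smoothly to a harmonic function $p_{ij}=-p_{ji}$, with $|p_{ij}|\le C(1+|x|)^{3/2}$.

\medskip\noindent{\it Step two: boundary conditions.} Near a point of an axis with direction $e$, other than a tetrahedral vertex, apply Lemma \ref{lemma tube} with $\kappa=Ch_k\rho_k^{-\g}$. After rescaling, $r_*$ becomes $C\e_k^{1/(1-\g)}=o(\e_k)$. In the limit, \eqref{tube} gives
\[
|\nabla p_{ij}|\le Cs^{\g-1}\,,\qquad\Big|\sum p_{ij}\Big|\le Cs^\g\,.
\]
Test the rescaled form of \eqref{first variation} with $Z=\varphi(t)\psi\,b$. Here $b\perp e$ is constant, and the cut-off function $\psi$ equals one near the axis and depends only on $s$ near each face. The liquid term vanishes, since $\Div Z=0$ near the axis. Within a small distance $\delta$ of the axis the tangential divergence is $-\varphi'(\nu\cdot e)(\nu\cdot b)$. By Lemma \ref{lemma tube} its integral is $O(\e_k\delta^\g)+o(\e_k)$. On the rest of each sheet the integrand with respect to $dt\,ds$ is
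\[
\varphi\,\pa_s\psi\;b\cdot\nabla s+(b\cdot\nu_{ij})\,\nabla u^k_{ij}\cdot\nabla(\varphi\psi)+O(|\nabla u^k_{ij}|^2)\,.
\]
The integrals of the first terms cancel, because the three vectors $\nabla s$ add up to zero. Divide by $\e_k$, let $k\to\infty$, and then let $\delta\to0$. We obtain
\[
\sum(b\cdot\nu_{ij})\int\nabla p_{ij}\cdot\nabla(\varphi\psi)=0\,.
\]
Since $\nabla p_{ij}$ is integrable, a cut-off argument shows that test functions vanishing on the axis contribute nothing. So the differences of the $p_{ij}$ satisfy the Neumann condition weakly, while their sum vanishes on the axis. By even and odd reflection, the $p_{ij}$ are smooth up to the axis, where
\begin{equation}\label{junction}
p_{ij}+p_{jl}+p_{li}=0\,,\qquad\pa_sp_{ij}=\pa_sp_{jl}=\pa_sp_{li}\,.
\end{equation}

\medskip\noindent{\it Step three: $p$ is an infinitesimal rigid motion.} For a plane this is Liouville's theorem. For a $Y$-cone it follows from Liouville's theorem after the two reflections.

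A $T$-cone meets the unit sphere in six arcs of length $\alpha=\arccos(-1/3)$. Expand $p$ in the eigenfunctions $\phi$ of $-d^2/d\theta^2$ on this net, with the self-adjoint conditions \eqref{junction}. Since $p$ is bounded near the vertex and grows at most like $r^{3/2}$, only terms $r^\mu\phi$ with eigenvalue $\mu^2$ and $0\le\mu\le3/2$ occur. If $\mu=0$, then $\phi$ is constant on each arc, and $\phi_{ij}=a\cdot\nu_{ij}$ for some $a$.

If $0<\mu\le3/2<\pi/\alpha$, then $\sin(\mu\alpha)\neq0$. So $\phi$ is determined by the common derivatives $g_1,\dots,g_4$ at the four vertices of the net. The first condition in \eqref{junction} becomes $\sum_{m\ne l}g_m=3\cos(\mu\alpha)g_l$. Hence $\cos(\mu\alpha)=-1/3$ and $\mu=1$. The eigenspace has dimension three, and is filled by the infinitesimal rotations.

\medskip\noindent{\it Step four: conclusion.} After rigid motions of size $O(\e_k)$ we may assume that $p=0$. Then $U^k$ is $o(\e_k)$-close to $\bC$ away from the axes. Let $y$ lie on an axis, and let $r$ be small. By \eqref{beta bound}, $U^k$ is $C\e_kr^\g$-close to some cone in $B_r(y)$. Its faces are within $C\e_kr^\g+o(\e_k)$ of those of $\bC$, as one sees on disks away from the axes. As $r$ is arbitrary, $U^k$ is $o(\e_k)$-close to $\bC$ in $B_2$. This contradicts $\beta(x_k,\rho_k)=h_k$.
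\end{proof}

Take nearly optimal cones in the balls $B_R$, $R=2^m$. By (F3), a face meeting $B_{R/2}$ persists at all larger scales. Its normal converges at the rate $R^{\g-1}$, and its plane passes within $CR^\g$ of the origin. Hence $U$ has a unique blow-down $\bC$, with vertex at the origin, and for every $\g\in(0,1)$
\begin{equation}\label{close}
\text{$U$ is $C_\g R^\g$-close to $\bC$ in $B_R$ for all $R\ge1$}\,.
\end{equation}
If $\bC$ has one or two chambers, then $U$ is a translate of $\bC$, by Lemma \ref{lemma dry} and (F1). To treat the other cases we need a planar result, which already uses erosion and translation.

\begin{lemma}\label{lemma planar}
The cross-section of $\bY$ is an entire minimizer in the plane. Consequently, by slicing, $\bY$ is an entire minimizer.
\end{lemma}

\begin{proof}
We use $C_i^Y$, $w_i$ and $\BB$ for the planar versions of these objects. Let $V$ differ from the cross-section inside $B_{\rho/2}$, with $\rho$ large. Close up the three chambers by replacing $C_i^Y$ with $C_i^Y\cap B_\rho$ in the definition of $\bY_i$, and close up $V$ in the same way. We have to compare the sums of perimeter minus area.

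Decompose the chambers of $V$ into components, fill the holes, and discard whatever lies in a hole \cite{ACMM}. This does not increase the sum, and leaves disjoint Jordan domains $O$ with rectifiable boundaries. Let $O'$ be the set of points of $O$ at distance more than one from $\pa O$. By \cite{SzN}, the inner parallel strip of width $r$ has area at most $rP(O)-\pi r^2$ when $r$ does not exceed the inradius. So $P(O)-|O|\ge\pi-|O'|$ if $O'\ne\emptyset$, and $P(O)-|O|\ge0$ otherwise.

The sets $O'$ are at mutual distance at least two. Translate the three large ones by $w_1,w_2,w_3$, and leave the others in place. They remain disjoint and lie in $B_\rho$. The sum is therefore at least $3\pi-|B_\rho|$, which is its value for $\bY$.
\end{proof}

If $\bC$ is the $T$-cone, let $\Pi_R=\{x:-v_l\cdot x\le R\ \ \forall l\}$. If $\bC$ is the $Y$-cone, let $\Pi_R$ be the prism $\{|t|\le R,\ s\le R\text{ for each face}\}$, and in this case read $\bS=\bY$. The faces of $\bC$ meet $\pa\Pi_R$ orthogonally. The facets of $\Pi_R$ that meet an axis are equilateral triangles, which we call {\bf caps}. Let $n$ denote the outer normal to $\Pi_R$, and set
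\[
X(R):=\E(U;\Pi_R)-\E(\bS;\Pi_R)\,.
\]

\begin{proposition}\label{prop radii}
If $\bC$ is the $Y$-cone, then $U$ is a translate of $\bY$. If $\bC$ is the $T$-cone, then $U$ has exactly four chambers, and there are $R_k\to\infty$ and $a_k=o(R_k)$ such that
\begin{equation}\label{upper}
\limsup_{k\to\infty}X(R_k)\le-2V_0\,.
\end{equation}
Moreover, let $d_i^*$ be the distance from the complement of $\bS_i+a_k$. For $x\in\pa\Pi_{R_k}\cap U_i$, let $\tau_i(x)$ be the largest value of $|\nu\cdot n(x)|$ at the points of $\pa U_i$ nearest to $x$. Then, on $\pa\Pi_{R_k}$,
\begin{equation}\label{wall}
\begin{gathered}
\sup|\min\{d_i,2\}-\min\{d_i^*,2\}|\to0\,,\qquad\int_{\{0<d_i\le1\}}\tau_i\,d\H^2\to0\,,\\
\int_{\{d_i>0\}}(1-d_i)_+\,d\H^2-\int_{\{d_i^*>0\}}(1-d_i^*)_+\,d\H^2\to0\,.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Fix $\g\in(0,1)$, to be chosen later. The constants $C_0,C_1$ are absolute, while $C_\g$ may depend on $\g$ and $U$. All radii $R$ are large.

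\medskip\noindent{\it Step one: slices.} By \eqref{close}, Lemma \ref{lemma tube} and (F1), the film meets $\pa\Pi_R$ in dry graphs over the traces of the faces, except in one disk of fixed radius $r_1$ in each cap. We take $r_1$ so large that the slopes are small. In the cap $l$ the three graphs end at three points of the boundary of the disk. Let $z_l$ be the Fermat point of these points, and continue the graphs by segments up to $z_l$. We obtain height functions $f_{ij}$ on the traces of the faces. With $s$ the distance along the trace from the nearest $z_l$, they satisfy
\begin{equation}\label{f}
f_{ij}=z_l\cdot\nu_{ij}\ \text{ at }z_l\,,\qquad|f_{ij}'|\le C_\g(1+s)^{\g-1}\,.
\end{equation}

Let $\xi(R)$ be the sum over the facets of the planar energy of the slice of $U$ minus that of $\bS$. By Lemma \ref{lemma planar}, in each disk the slice has at least the energy of the standard cross-section built on the three segments. That energy is twice the length of the segments, minus a fixed constant. The distances from an interior point to the sides of a cap have a constant sum. Therefore
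\begin{equation}\label{xi}
\xi(R)\ge2\sum\int\Big(\sqrt{1+|f_{ij}'|^2}-1\Big)\ge\frac12\sum\int|f_{ij}'|^2\,.
\end{equation}
By the coarea formula, for $R<R'$,
\begin{equation}\label{coarea}
X(R')-X(R)\ge\int_R^{R'}\xi+\frac12\sum_i\int_{\pa U_i\cap(\Pi_{R'}\setminus\Pi_R)}(\nu\cdot n)^2\,d\H^2\,.
\end{equation}
In particular $X$ is nondecreasing for large $R$. The constancy of the sum of the distances also shows that $\E(\bS+a;\Pi_R)=\E(\bS;\Pi_R)$ when $|a|\ll R$.

\medskip\noindent{\it Step two: a competitor.} Let $\omega_R$ be the largest oscillation of an $f_{ij}$, and let
\[
J(R):=\omega_R^2+\sum\int\Big(s|f_{ij}'|^2+\frac{|f_{ij}-z_l\cdot\nu_{ij}|^2}s\Big)\,.
\]
Let $\mu(R)$ be the total area by which the slice of $U$ differs, within $3r_1$ of each $z_l$, from the standard cross-section centered at $z_l$. We claim that for a.e.\ $R$
\begin{equation}\label{competitor}
X(R)\le C_0J(R)+C_0\mu(R)\,.
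\end{equation}

The values of the $f_{ij}$ at the midpoints of the traces have cyclic sums $O(\omega_R)$. So they are within $C\omega_R$ of the numbers $a\cdot\nu_{ij}$, for some $a=O(R^\g)$. If the axis $l$ of $\bC+a$ meets its cap at $a_l$, then $|z_l-a_l|\le C\omega_R$.

The competitor equals $\bS+a$ in $\Pi_{R/2}$. At the level $t\in[R/2,R]$ of the axis $l$, we translate the standard cross-section by $(2t/R-1)(z_l-a_l)$. We spread this displacement over the faces with cut-off functions of gradient $O(1/R)$. This gives height functions $u^0_{ij}$ with $|\nabla u^0_{ij}|\le C\omega_R/R$.

On the trace let $\phi=(f_{ij}-u_{ij}^0)\chi$, where $\chi$ grows linearly from $0$ at $s=r_1$ to $1$ at $s=2r_1$, and is constant elsewhere. Extend $\phi$ into the face as $\phi\cdot(1-\tau/(cs))_+$, where $\tau$ is the depth below $\pa\Pi_R$, and add it to $u^0_{ij}$. The extension vanishes near the liquid. Its Dirichlet integral is at most $C\int(s|\phi'|^2+\phi^2/s)\le CJ(R)$.

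Each slice of the competitor consists of translated standard cross-sections continued by graphs. As in step one, its energy in $\Pi_R$ exceeds that of $\bS$ by at most a constant times the Dirichlet integrals of the heights and of the displacements. This is at most $C_0J(R)$. Its trace on $\pa\Pi_R$ differs from that of $U$ by an area of at most $C_0\mu(R)$. This proves \eqref{competitor}.

\medskip\noindent{\it Step three: $X$ is bounded.} We have $\mu\le C_\g$. By \eqref{f}, $J(R)\le C_\g R^{2\g}$. By \eqref{xi} and the Cauchy--Schwarz inequality, $J(R)\le CR\,\xi(R)$ with $C$ absolute. Hence, for a.e.\ large $R$,
\[
X(R)\le C_\g R^{2\g}\,,\qquad X(R)\le C_1RX'(R)+C_\g\,.
\]
Choose $\g<\min\{1/2,1/(2C_1)\}$. If $X$ ever exceeded the constant in the second inequality, it would grow at least like $R^{1/C_1}$, against the first. So $X$ is bounded above.

\medskip\noindent{\it Step four: the borders.} Translate $U$ by points $-z_l$, with $R\to\infty$. By \eqref{coarea} and step three, every limit is a minimizer invariant along the axis. Its cross-section is a planar minimizer. Outside a disk it consists of three dry graphs whose slopes tend to zero.

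By Lemma \ref{lemma basic}, the cross-section has no bounded components and its boundaries have nonnegative curvature. So it has three chambers, and they are convex. Two of them meet in a convex set, which must be a half-line parallel to the corresponding face. The rest of each boundary is an arc of curvature one, which turns by $\pi/3$. So the cross-section is standard. It follows that $\mu(R)\to0$, and that $U$ converges to the standard border along each axis. Any further chamber would be bounded, so there is none.

\medskip\noindent{\it Step five: good radii.} By step three we can choose $R_k\to\infty$, satisfying \eqref{competitor}, such that
\begin{equation}\label{good}
R_k\,\xi(R_k)\to0\,,\qquad R_k\,[X(R_k+10)-X(R_k-10)]\to0\,.
\end{equation}
Then $J(R_k)\to0$ and $\limsup X(R_k)\le0$.

Suppose that $\bC$ is the $Y$-cone, with axis $\R e$. Step one applies to every slice of $\Pi_R$ orthogonal to $e$. Hence $X(R)\ge\frac12\sum_i\int_{\pa U_i\cap\Pi_R}(\nu\cdot e)^2$. So $U$ is invariant along $e$, and it is standard by step four.

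Suppose that $\bC$ is the $T$-cone. Let $T_i'$ be a compact subset of the interior of $T_i$, and put
\[
A_i':=\{x\in C_i:x\cdot\om\le h_{A_i}(\om)\ \ \forall\om\in T_i'\}\supset A_i\,.
\]
Then $C_i\setminus A_i'$ is bounded. So in step two we may replace $\bS_i+a$ with $A_i'-w_i+\BB+a$. By \eqref{steiner}, applied after truncation by a distant half-space, this changes the energy by
\[
\sum_i\Big(|C_i\setminus A_i'|+\int_{T_i}h_{A_i'}\Big)\le V_0+\sum_i\int_{T_i'}h_{A_i}\,.
\]
As $T_i'$ exhausts the interior of $T_i$, the right side tends to $V_0-3V_0$, by Theorem \ref{thm schneider}(iii). This proves \eqref{upper}.

Finally, let $a_k$ be the vector $a$ of step two at $R=R_k$. Within $3r_1$ of the points $z_l$, the limits in \eqref{wall} follow from step four and $|z_l-a_l|\to0$. Elsewhere along a trace, let $\sigma$ be the supremum of $|\nabla u_{ij}|$ within distance four. By \eqref{xi}, \eqref{coarea}, \eqref{good} and interior estimates for minimal graphs,
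\[
\sup\sigma\to0\,,\qquad\int\sigma^2=o(1/R_k)\,,\qquad\int\sigma=o(1)\,.
\]
The heights are within $C\omega_{R_k}+C\sigma$ of $a_k\cdot\nu_{ij}$, and $\tau_i\le\sigma$. On each line normal to the face, the integral of $(1-d_i)_+$ over $U_i$ is $\frac12+O(\sigma^2)$. This gives \eqref{wall}.
\end{proof}

\section{Proof of Theorem \ref{thm main}: classification}\label{sec main}

The next inequality is due to Topping \cite{Top}; see also Miura \cite{Miu}. We need it with $H^+$ and with edges, so we include a proof. It follows Topping's idea of filling the holes of planar sections, with a trapped region in place of his mean-convex hull.

\begin{lemma}\label{lemma topping}
Let $\Omega$ be a bounded component of an intersection of finitely many smooth domains with transversal boundaries. Let $\theta$ be the exterior angle along its edges. Then
\[
2M(\Omega)\le\int_{\pa\Omega}H^+\,d\H^2+\int_{\rm edges}\theta\,d\H^1\,.
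\]
\end{lemma}

\begin{proof}
By passing to small outer parallel sets and smoothing, we may assume that $\Omega$ is smooth. We may also fill its cavities. Fix a ball $B_R\supset\overline\Omega$, a number $0<\eta<2/R$, and a smooth function $g$ on $\pa\Omega$ with $H^+\le g\le H^++\eta$. Let $q\ge\eta$ be smooth, equal to $\eta+g$ on $\pa\Omega$, nonincreasing along outer normals, and equal to $\eta$ outside $\Omega$ beyond distance $\delta$.

Then $H<q$ on $\pa\Omega$ and $H>q$ on $\pa B_R$. We apply the theorem of Andersson and Metzger on the trapped region \cite[Theorem 7.3]{AM}, with second fundamental form $-q/2$ times the metric. It says that among the smooth domains between $\Omega$ and $B_R$ satisfying $H\le q$ there is a largest one, $F$, and that $H=q$ on $\pa F$.

Let $O$ be either $F$, or the union of $F$ with a thin flat slab whose rounded rim lies inside $F$. Minimize $P(G)-\int_Gq$ among the sets with $O\subset G\subset B_R$. A minimizer has a $W^{2,p}$ boundary for all $p<\infty$, and does not touch $\pa B_R$. It satisfies $H\ge q$, with equality off $\pa O$. On $\pa O$ it satisfies $H\le q$ a.e., since $\pa O$ does. So it is smooth with $H=q$, and therefore $G=F$.

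The first choice of $O$ shows that enlarging $F$ within $B_R$ does not decrease its perimeter. The second shows that no transversal planar section of $F$ has a hole. Thus almost every plane meeting $\Omega$ cuts $\overline F$ in a set with Euler characteristic $\chi\geq1$. By the Crofton formula,
\[
\int_{\pa F}q\,d\H^2=\int_{\pa F}H\,d\H^2=\int_{\SS^2}\int_\R\chi(\overline F\cap\{x\cdot\om=t\})\,dt\,d\H^2(\om)\ge2M(\Omega)\,.
\]
Divide $\pa\Omega$ into small patches $Q$, and add to $F$ the normal cylinder of height $\delta$ over one of them. This comparison shows that $\pa F$ has area at most $\H^2(Q)+O(\delta)$ in that cylinder. Also $P(F)\le4\pi R^2$. Hence
\[
\int_{\pa F}q\,d\H^2\le4\pi R^2\eta+\sum_Q\H^2(Q)\sup_Qg+O(\delta)\,.
\]
Let $\delta\to0$, refine the patches, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof that every entire minimizer is one of those listed in Theorem \ref{thm main}]
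By Section \ref{sec infinity} we may assume that the blow-down of $U$ is the $T$-cone. We use the notation of Proposition \ref{prop radii} and write $\Pi=\Pi_{R_k}$. For an open set $O$, let $M^*(O)$ be the sum of $M$ over the components of $O$.

\medskip\noindent{\it Step one: one chamber.} Fix $i$ and write $d=d_i$. Let $\Omega_{i,s}=\{d>s\}\cap\operatorname{int}\Pi$. We prove that
\begin{equation}\label{one chamber}
\int_0^12(1-s)M^*(\Omega_{i,s})\,ds\le P(U_i;\Pi)-|\{0<d<1\}\cap\Pi|+\mathcal B(d)+C\int_{\pa\Pi\cap\{0<d\le1\}}\tau_i\,,
\end{equation}
where, with $\theta_0$ the exterior angle along the edges of $\Pi$,
\[
\mathcal B(d):=\frac\pi2\int_{\pa\Pi\cap\{d>0\}}(1-d)_+\,d\H^2+\theta_0\int_{\text{edges of }\Pi}\int_0^{\min\{d,1\}}(1-s)\,ds\,d\H^1\,.
\]

Let $\varphi(s)=\min\{(s/\sigma-1)_+,(1-s)_+\}$ with $\sigma$ small. Let $f=d*\rho_\e-\e\le d$, where $\rho_\e$ is a mollifier and $\e<\sigma/2$. In $U_i$ we have $\Delta d\le0$. Since $d^2-|x|^2$ is concave, we also have $d\,\nabla^2d\le{\rm Id}-\nabla d\otimes\nabla d$. So on $\{f>\sigma\}$, with $e=\nabla f/|\nabla f|$,
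\[
\Delta f\le0\,,\qquad\nabla^2f[e,e]\le\frac2\sigma\,(1-|\nabla f|^2)\,.
\]
The mean curvature of the superlevel sets of $f$ satisfies $|\nabla f|H=-\Delta f+\nabla^2f[e,e]$. By the coarea formula and the divergence theorem, as $\e\to0$,
\begin{align*}
\int\varphi(s)\int_{\{f=s\}\cap\Pi}H^+\,d\H^2\,ds&\le\int_\Pi\varphi(f)(-\Delta f)+o(1)\\
&=\int_\Pi\varphi'(f)|\nabla f|^2-\int_{\pa\Pi}\varphi(f)\,\pa_nf+o(1)\,.
\end{align*}
Along $\{f=s\}\cap\pa\Pi$ the exterior angle is at most $\frac\pi2(1+|e\cdot n|)$. By the coarea formula on $\pa\Pi$, these edges contribute at most $\frac\pi2\int_{\pa\Pi}\varphi(f)(1+|\pa_nf|)$. The edges of $\Pi$ give the second term of $\mathcal B$.

Apply Lemma \ref{lemma topping} to the components of $\{f>s\}\cap\operatorname{int}\Pi$, for a.e.\ $s$. These sets lie in $\Omega_{i,s}$ and exhaust it as $\e\to0$, so the lower limit of their $M^*$ is at least $M^*(\Omega_{i,s})$. Also $\limsup|\pa_nf|\le\tau_i$. Let $\e\to0$ and then $\sigma\to0$. Since $\int_\Pi\varphi'(d)\to P(U_i;\Pi)-|\{0<d<1\}\cap\Pi|$, we obtain \eqref{one chamber}.

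For $\bS_i+a_k$ the corresponding sets
\[
\Omega^*_{i,s}=\operatorname{int}\big((C_i+a_k-w_i+(1-s)\BB)\cap\Pi\big)
\]
are convex and meet $\pa\Pi$ orthogonally. Their boundary area in $\Pi$ has derivative $-\int H$ with respect to $s$. For convex sets Lemma \ref{lemma topping} is an equality. So \eqref{one chamber} is an equality for $\bS_i+a_k$, with no last term.

\medskip\noindent{\it Step two: summing over the chambers.} Points of $\{d_i>1\}$ and $\{d_j>1\}$ are more than $2=|w_i-w_j|$ apart. Hence the sets
\[
K_i:=\{d_i>1\}+w_i
\]
are disjoint. Let $G=\Hol(K_1,\dots,K_4)$. We have $-v_l\cdot w_i=-1/\sqrt6$ for $l\ne i$, and $U_i$ stays far from the facet $i$ of $\Pi$. So, with $\Pi'=\Pi_{R_k-1/\sqrt6}$,
\[
\sum_i|\{d_i>1\}\cap\Pi|=\sum_i|K_i\cap\Pi'|=|\Pi'|-|G\cap\Pi'|\,.
\]
For $\bS+a_k$ the set $G$ is null. By \eqref{wall}, $\mathcal B(d_i)-\mathcal B(d_i^*)\to0$. Subtract the equalities for $\bS+a_k$ from \eqref{one chamber}, and sum over $i$. This gives
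\begin{equation}\label{summed}
X(R_k)\ge|G\cap\Pi'|+\int_0^12(1-s)\sum_i\big[M^*(\Omega_{i,s})-M(\Omega^*_{i,s})\big]\,ds-o(1)\,.
\end{equation}

\medskip\noindent{\it Step three: passing to the limit.} Let $O_{i,s}$ be the component of $\{d_i>s\}$ containing the far part of the ray through $v_i$. Let $m_s$ be the sum of $M$ over all the other components of the four sets $\{d_i>s\}$. Let $\Omega'$ be the component of $\Omega_{i,s}$ at the vertex of $\Pi$ on that ray. It exhausts $O_{i,s}$ as $k\to\infty$.

If $\om\notin T_i$, the supremum of $x\cdot\om$ over $\Omega^*_{i,s}$ is attained on $\pa\Pi$. By \eqref{wall}, the connected set $\pa\Pi\cap\{d_i^*>s+o(1)\}$ lies in the closure of $\Omega'$. So $h_{\Omega'}(\om)\ge h_{\Omega^*_{i,s}}(\om)-o(1)$, uniformly in $\om$ and $s$. If $\om\in T_i$, then $h_{\Omega^*_{i,s}}(\om)=(a_k-w_i)\cdot\om+1-s$. The terms in $a_k$ cancel when we integrate over $T_i$ and sum over $i$. Put
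\[
g_{i,s}(\om):=h_{O_{i,s}}(\om)+w_i\cdot\om-(1-s)\,,\qquad\om\in T_i\,.
\]
The functions $h_{\Omega'}$ are bounded below, so \eqref{upper}, \eqref{summed} and Fatou's lemma give
\begin{equation}\label{lower}
-2V_0\ge\int_0^12(1-s)\Big[\,|G|+m_s+\sum_i\int_{T_i}g_{i,s}\Big]ds\,.
\end{equation}

\medskip\noindent{\it Step four: conclusion.} Fix $s$ for which the bracket is finite, and let
\[
D_i:=\{x:x\cdot\om\le g_{i,s}(\om)\ \ \forall\om\in T_i\}\,.
\]
If $x\in O_{i,s}$ and $d_i(x)>1$, then $B_{1-s}(x)\subset O_{i,s}$, and so $x+w_i\in D_i$. Thus $\Hol(D)$ is covered by $G$ and by translates of the other components of the sets $\{d_i>s\}$. By \eqref{steiner},
\[
|\Hol(D)|^{1/3}\le|G|^{1/3}+(48\pi^2)^{-1/3}m_s\,.
\]
By \eqref{V0}, the number $c_0=1-3V_0^{2/3}(48\pi^2)^{-1/3}$ is positive. Since $h_{D_i}\le g_{i,s}$ on $T_i$, Theorem \ref{thm hollow} shows that the bracket in \eqref{lower} is at least
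\[
|G|-3V_0^{2/3}|G|^{1/3}+c_0m_s\ge-2V_0\,.
\]

As $\int_0^12(1-s)\,ds=1$, all these inequalities are equalities for a.e.\ $s$. Hence $m_s=0$ and $|G|=|\Hol(D)|=V_0$. Moreover $D_i=A_i+a$ for some $a$, and $g_{i,s}=h_{D_i}$ a.e.\ on $T_i$. Since $m_s=0$, we have $O_{i,s}=\{d_i>s\}$ and $K_i\subset D_i$. The $D_i$ have disjoint interiors and $|G|=|\Hol(D)|$, so $K_i$ has full measure in $A_i+a$. In particular $a$ does not depend on $s$, and $U_i$ contains the interior of $\bN_i+a$.

Finally, $g_{i,s}=h_{D_i}$ a.e.\ gives $\{d_i>s\}\subset A_i+a-w_i+(1-s)\BB$. Letting $s\to0$ we find that $U_i\subset\bN_i+a$. Hence $U=\bN+a$.
\end{proof}

\section{Proof of Theorem \ref{thm dry limit} and minimality of the node}\label{sec last}

\begin{proof}[Proof of Theorem \ref{thm dry limit}]
Rescale, so that $U^k$ minimizes $\E$ in $B_{\Lambda_k}$. Call a ball {\it balanced} if four chambers each fill more than a fifth of it. There is $\ell\geq1$ such that a ball $B_r(x)$ meeting all four chambers of a $T$-cone has its center within $\ell r$ of the vertex.

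By hypothesis, $B_{\delta_k\Lambda_k}$ is balanced for some $\delta_k\to0$ with $\delta_k\Lambda_k\to\infty$. Consider the balanced balls $B_r(x)$ with $r\ge1$ and $|x|+4\ell r\le4\ell\delta_k\Lambda_k$. Choose one of them, $B_{r_k}(y_k)$, whose radius is at most $4/3$ times the infimum of their radii.

Suppose that $r_k\to\infty$ along a subsequence. Then $(U^k-y_k)/r_k$ subconverges to a cone with four chambers meeting $B_1$. This is a $T$-cone with vertex $z$, $|z|\le\ell$. For large $k$ the ball $B_{r_k/2}(y_k+r_kz)$ is balanced and satisfies the constraint. This contradicts the choice of $r_k$.

So $r_k$ is bounded. Every subsequential limit of $U^k-y_k$ is then an entire minimizer with at least four chambers. By Section \ref{sec main} it is a rigid copy of $\bN$. Since $y_k/\Lambda_k\to0$, the theorem follows after correcting $y_k$ by bounded translations.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm main}]
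The single chamber and the half-spaces are clearly minimizers, and $\bY$ is one by Lemma \ref{lemma planar}. For $\bN$, let $U^k$ minimize $\E$ among the partitions that agree with $\bS$ outside $B_k$. Along a subsequence, $U^k/k$ converges to a partition $V$ without liquid. It agrees with the $T$-cone outside $B_1$, and its total perimeter in $B_2$ is no larger.

We use the paired calibration of \cite{LM}, with $w_j=0$ for any further label $j$. The flux $\sum_i\int_{B_2\cap\pa^*V_i}w_i\cdot\nu_{V_i}$ is the same for $V$ as for the cone. It is at most the total perimeter, because $|w_i-w_j|\le2$, and it equals the total perimeter for the cone. So equality holds for $V$. Hence $V$ has four chambers, and each interface has normal $\nu_{ij}$. It follows that $V_i+C_i\subset V_i$. Since $V_i$ agrees with $C_i$ outside $B_1$, moving in the directions $v_i+v_j$ shows that $V_i\subset C_i$. So $V$ is the $T$-cone.

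Theorem \ref{thm dry limit} now shows that $\bN$ is a limit of minimizers in balls exhausting $\R^3$. It is therefore an entire minimizer.
\end{proof}

\begin{thebibliography}{ACMM}
\bibitem[ACMM]{ACMM} L. Ambrosio, V. Caselles, S. Masnou, J.-M. Morel, Connected components of sets of finite perimeter and applications to image processing, J. Eur. Math. Soc. 3 (2001).
\bibitem[AFP]{AFP} L. Ambrosio, N. Fusco, D. Pallara, {\it Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem[AM]{AM} L. Andersson, J. Metzger, The area of horizons and the trapped region, Comm. Math. Phys. 290 (2009).
\bibitem[Bra]{Bra} K. Brakke, Instability of the wet cube cone soap film, Colloids Surf. A 263 (2005).
\bibitem[BM]{BM} K. Brakke, F. Morgan, Instability of the wet $X$ soap film, J. Geom. Anal. 8 (1998).
\bibitem[CL]{CL} M. Caselli, Z. Lihn, Tetrahedral points and classification of Almgren-minimizing sets in $\R^3$, arXiv:2610.24362.
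\bibitem[Dav]{Dav} G. David, H\"older regularity of two-dimensional almost-minimal sets in $\R^n$, Ann. Fac. Sci. Toulouse Math. 18 (2009).
\bibitem[KMS1]{KMS1} D. King, F. Maggi, S. Stuvard, Plateau's problem as a singular limit of capillarity problems, arXiv:1907.00551.
\bibitem[KMS2]{KMS2} D. King, F. Maggi, S. Stuvard, Collapsing and the convex hull property in a soap film capillarity model, arXiv:2002.06273.
\bibitem[KMS3]{KMS3} D. King, F. Maggi, S. Stuvard, Smoothness of collapsed regions in a capillarity model for soap films, arXiv:2007.14868.
\bibitem[LM]{LM} G. Lawlor, F. Morgan, Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms, Pacific J. Math. 166 (1994).
\bibitem[Mag]{Mag} F. Maggi, {\it Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem[MNR1]{MNR1} F. Maggi, M. Novack, D. Restrepo, Plateau borders in soap films and Gauss' capillarity theory, arXiv:2310.20169.
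\bibitem[MNR2]{MNR2} F. Maggi, M. Novack, D. Restrepo, Wetting theorems in capillarity theory, arXiv:2610.19116.
\bibitem[MSS]{MSS} F. Maggi, A. Scardicchio, S. Stuvard, Soap films with gravity and almost-minimal surfaces, Discrete Contin. Dyn. Syst. 39 (2019).
\bibitem[Miu]{Miu} T. Miura, Topping's diameter conjecture for immersed surfaces, arXiv:2611.01589.
\bibitem[PWB]{PWB} R. Phelan, D. Weaire, K. Brakke, Computation of equilibrium foam structures using the Surface Evolver, Experiment. Math. 4 (1995).
\bibitem[Sch1]{Sch1} R. Schneider, A Brunn--Minkowski theory for coconvex sets of finite volume, Adv. Math. 332 (2018).
\bibitem[Sch2]{Sch2} R. Schneider, Minkowski type theorems for convex sets in cones, Acta Math. Hungar. 164 (2021).
\bibitem[Sim]{Sim} L. Simon, Schauder estimates by scaling, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem[SzN]{SzN} B. Sz.-Nagy, \"Uber Parallelmengen nichtkonvexer ebener Bereiche, Acta Sci. Math. (Szeged) 20 (1959).
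\bibitem[Tay]{Tay} J. E. Taylor, The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces, Ann. of Math. 103 (1976).
\bibitem[Top]{Top} P. M. Topping, Sharp diameter estimates via integral geometry, arXiv:2610.34367.
\bibitem[Wel]{Wel} J. Wellington, Isoperimetric clusters with a liquid phase, arXiv:2609.32145.
\end{thebibliography}

\end{document}
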